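\documentclass[oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{corollary*}{Corollary}
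\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Quantum unique ergodicity in the depth aspect for split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a simply connected, almost simple Chevalley group of rank at least two, and let $p$ be a prime larger than its Coxeter number. We prove that the mass of a Borel Eisenstein series with regular even nebentypus of conductor $p^k$ equidistributes as $k\to\infty$. We prove the same for cusp forms with regular nebentypus which satisfy the Ramanujan conjecture, such as cohomological Siegel eigenforms of general type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{LS}, Luo and Sarnak show that the mass of the Eisenstein series $E(z,\frac12+it)$ on the modular surface grows like $\log t$ and becomes equidistributed. This is the counterpart for the continuous spectrum of the quantum unique ergodicity conjecture. Kowalski, Michel and VanderKam \cite{KMV} proposed a version of the conjecture in the \emph{level aspect}, in which the mass of a form of large level is pushed forward to a fixed quotient. For $\GL_2$ this is known for holomorphic newforms \cite{Nel1,NPS}, for Eisenstein series \cite{PY}, and for principal series newvectors on compact quotients of $\GL_2(\QQ_p)$ \cite{Nel2}. Much less is known in higher rank, where the relevant integrals are in general not Euler products. In the archimedean aspect there are results for division algebras of prime degree \cite{SV} and for degenerate Eisenstein series on $\GL_n$ \cite{Zha}. For Siegel cusp forms of large weight, equidistribution is known on average \cite{CL}, and for Saito--Kurokawa lifts under the generalised Riemann hypothesis \cite{JLS}. We know of no result for individual forms in the level aspect on a simple group of higher rank.

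In this paper, we treat all split simple groups in the \emph{depth aspect}, where the level runs through the powers of a prime. Let $G$ be a split, simply connected, almost simple group over $\ZZ$ of rank $r\geq2$, with Borel subgroup $B=TN$, and put $X=G(\ZZ)\backslash G(\RR)$. Fix a prime $p$ larger than the Coxeter number of $G$. For $q=p^k$ with $k\geq 2$, let $I(q)\subset G(\ZZ_p)$ and $\Gamma_0(q)\subset G(\ZZ)$ be the preimages of $B(\ZZ/q)$. A character $\chi$ of $T(\ZZ/q)$ defines a character of each of these groups. We call $\chi$ \emph{regular} if $\chi\circ\alpha^\vee$ is a primitive character modulo $q$ for every root $\alpha$, and \emph{even} if it is trivial on $T(\ZZ)$. For example, the composite of the weight $\rho$ with a primitive even Dirichlet character has both properties.

For even $\chi$ and $\nu\in i\af^*$, the Eisenstein series of level $q$ and nebentypus $\chi$ is defined by analytic continuation of
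\[
E(g,\chi,\nu)=\sum_{\gamma\in B(\ZZ)\backslash\Gamma_0(q)}\chi(\gamma)\,e^{\pair{\nu+\rho}{H(\gamma g)}},\qquad g\in G(\RR)
\]
(see \S\ref{Notation} for the notation). Let $z_G$ be the volume of the zonotope $\sum_{\alpha>0}[0,1]\alpha^\vee$, normalised so that the coroot lattice has covolume one. Let $d_1,\dots,d_r$ be the degrees of the Weyl group, and put $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. Our first result determines both the size and the distribution of the mass of this series.

\begin{theoremx}\label{ThmA}
Let $q_j\to\infty$ be powers of $p$, let $\chi_j$ be a regular even character of $T(\ZZ/q_j)$, and let $\nu_j$ be a bounded sequence in $i\af^*$. Then for every $f\in C_c(X)$ and any Haar measure $dg$ on $G(\RR)$,
\[
\lim_{j\to\infty}\frac{1}{(\log q_j)^r}\int_{\Gamma_0(q_j)\backslash G(\RR)}f(g)\,|E(g,\chi_j,\nu_j)|^2\,dg=\frac{z_G}{\xi(d_1)\cdots\xi(d_r)}\int_Xf(g)\,dg .
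\]
\end{theoremx}

\begin{remark}
For $\SL_n$, the number $z_G$ counts the spanning trees of the complete graph on $n$ vertices, so $z_G=n^{n-2}$. For $\SL_3$ the constant in Theorem \ref{ThmA} is $36/\zeta(3)$.
\end{remark}

Our second result concerns cusp forms. It makes no assumption at the archimedean place.

\begin{theoremx}\label{ThmB}
Let $q_j\to\infty$ be powers of $p$, and let $S_j\ni p$ be finite sets of primes of bounded cardinality. Let $\varphi_j$ be a smooth unit vector in an irreducible cuspidal automorphic representation $\pi_j$ of $G(\Ab)$. Suppose that:
\begin{itemize}
\item $\varphi_j$ transforms under $I(q_j)$ by a regular character;
\item for every $\ell\notin S_j$, the vector $\varphi_j$ is fixed by $G(\ZZ_\ell)$ and $\pi_{j,\ell}$ is tempered.
\end{itemize}
Then for every bounded continuous function $f$ on $X$,
\[
\lim_{j\to\infty}\int_{G(\QQ)\backslash G(\Ab)}f(g)\,|\varphi_j(g)|^2\,dg=\frac1{\vol X}\int_Xf(g)\,dg .
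\]
\end{theoremx}

Say that a Siegel cusp form of degree $n$ is of \emph{general type} if it generates an irreducible representation of $\Sp_{2n}(\Ab)$ whose Satake parameters away from the level are those of a regular algebraic self-dual cuspidal representation of $\GL_{2n+1}(\Ab)$. These parameters are tempered by \cite{Clo}. Theorem \ref{ThmB} therefore has the following unconditional consequence, in which $\Gamma_0(q)$ is still the subgroup of Borel type and $d\mu$ is the invariant measure on the Siegel upper half-space $\mathfrak H_n$.

\begin{corollary*}
Let $n\geq2$ and $p>2n$. Let $F_j$ be a Siegel cusp form of general type, of degree $n$, of any weight $m_j>n$, and of level $\Gamma_0(q_j)$ with regular nebentypus, where $q_j\to\infty$ are powers of $p$. Then the pushforward of $\|F_j\|^{-2}|F_j(Z)|^2(\det\operatorname{Im}Z)^{m_j}d\mu(Z)$ to $\Sp_{2n}(\ZZ)\backslash\mathfrak H_n$ converges weakly to the uniform probability measure.
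\end{corollary*}

\begin{remark}
The proofs use ergodic theory at the prime $p$. They give no rate of convergence, and they do not apply to squarefree levels.
\end{remark}

\subsection{Outline of the paper}

The overall strategy is that of Lindenstrauss \cite{Lin}, with the real torus replaced by $T(\QQ_p)$ as in the work of Nelson \cite{Nel2}. In section \ref{SecPS} we show that our forms can be replaced by approximate eigenvectors of $T(\QQ_p)$ without changing their mass on $X$. The limits obtained in this way are then identified by the following result. The word ``tempered'' is explained in Definition \ref{DefTemp}.

\begin{theoremx}\label{ThmC}
Let $\psi_j$ be continuous functions on $G(\QQ)\backslash G(\Ab)$ which are tempered outside finite sets $S_j\ni p$ of bounded cardinality. Suppose that $|\psi_j|^2dg$ converges vaguely to a $T(\QQ_p)$-invariant probability measure $\mu$. Then the pushforward of $\mu$ to $X$ is $G(\RR)$-invariant.
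\end{theoremx}

The measure classification of Einsiedler and Lindenstrauss \cite{EL} reduces Theorem \ref{ThmC} to two statements. The first is positivity of entropy, for which we adapt the method of Bourgain--Lindenstrauss \cite{BL} and Silberman--Venkatesh \cite{SV}. The second is that $\mu$ gives no mass to the closed orbits of proper reductive subgroups. For large subgroups the usual amplifiers have too many returns, and this is a known obstacle (see \cite[\S1.3]{SV} and \cite{SS,dFS2}). We use instead the fact that a $U_\ell$-operator is a root of a Hecke polynomial, which is familiar from the norm relations for Euler systems of special cycles \cite{Bou}. This relation moves the mass of an eigenfunction in one chosen direction, and we choose a direction which leads away from the orbit.

It remains to show that the limits are probability measures. In section \ref{SecCusp} we use the same relation to prove that a tempered function approaches its constant terms exponentially fast in the mean, uniformly in the level and the spectral parameter. This extends the argument of Soundararajan \cite{Sou} for $\SL_2$; an extension to hyperbolic $4$-manifolds is given in \cite{dFS1}. In section \ref{SecEis} we combine this estimate with the Maass--Selberg relations. Theorem \ref{ThmC} is proved in section \ref{SecRig}, and Theorems \ref{ThmA} and \ref{ThmB} in section \ref{SecFinal}.

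\subsection{Notation and conventions}\label{Notation}

\begin{itemize}
\item $\Delta$ is the set of simple roots, $W$ is the Weyl group, $D=|W|$, and $\Nb$ is the unipotent subgroup opposite to $N$. We write $\af=X_*(T)\otimes\RR$. The half-sums of the positive roots and coroots are $\rho$ and $\rho^\vee$, and the fundamental coweights are $\varpi_\alpha\in\af$. Since $|W|=d_1\cdots d_r$ and $p>d_i$, we have $p\nmid|W|$.
\item The letter $\ell$ denotes a prime. We put $K_\ell=G(\ZZ_\ell)$, with principal congruence subgroups $K_\ell(\ell^m)$. We put $K^p=\prod_{\ell\neq p}K_\ell$ and $K=K_\infty K_pK^p$, where $K_\infty$ is the standard maximal compact subgroup of $G(\RR)$.
\item For a $\QQ$-group $L$ we put $[L]=L(\QQ)\backslash L(\Ab)$. By strong approximation, $X=[G]/K_pK^p$.
\item $H\colon G(\Ab)\to\af$ is the logarithm of the Iwasawa projection. Compact groups and the quotients $[U]$, for $U$ unipotent, have volume one, and so does $\af/X_*(T)$. The measure on $G(\Ab)$ is normalised by
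\[
\int_{B(\QQ)\backslash G(\Ab)}F(g)\,dg=\int_\af\int_K\int_{[N]}F(ne^Hk)\,e^{-2\pair\rho H}\,dn\,dk\,dH .
\]
Then $\vol[G]=\xi(d_1)\cdots\xi(d_r)$ by \cite{Lan}.
\item We fix a large $c_0$ and let $\mathfrak S\subset B(\QQ)\backslash G(\Ab)$ be the set where $\alpha(H(g))\geq-c_0$ for all $\alpha\in\Delta$. By reduction theory, the map $\mathfrak S\to[G]$ is surjective with fibres of bounded cardinality.
\item Vague convergence of measures is tested against compactly supported continuous functions. The letter $s$ denotes a bound for the cardinalities of the sets $S$ and $S_j$. Implied constants may always depend on $G$, $p$ and $s$.
\end{itemize}

\section{Preliminaries I: Hecke relations}

\begin{definition}\label{DefTemp}
A continuous function $\psi$ on $G(\Ab)$ is \emph{tempered at $\ell$} if it is right $K_\ell$-invariant and is an eigenfunction of the spherical Hecke algebra at $\ell$, with Satake parameter in the maximal compact subgroup of the dual torus. It is \emph{tempered outside $S$} if it is tempered at every $\ell\notin S$.
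\end{definition}

Let $\lambda$ be a non-zero dominant cocharacter. Let $U\subset N$ be the subgroup generated by the root groups with $\pair\alpha\lambda>0$, and put
\[
t=\lambda(\ell)\in T(\QQ_\ell),\qquad\delta=\ell^{\pair{2\rho}\lambda}.
\]
Let $U^\circ$ be either $U(\ZZ_\ell)$ or $U(\ell\ZZ_\ell)=U(\QQ_\ell)\cap K_\ell(\ell)$. The following is a form of the ``seed relation'' of \cite{Bou}.

\begin{lemma}\label{Seed}
If $\psi$ is tempered at $\ell$, then there is a monic polynomial $\sum_{i=0}^Dc_ix^i$, with all of its roots on the unit circle, such that
\[
\sum_{i=0}^Dc_i\,\delta^{i/2}\int_{U^\circ}\psi(gut^i)\,du=0\qquad\text{for all }g\in G(\Ab).
\]
In particular $|c_0|=|c_D|=1$ and $\sum|c_i|\leq2^D$.
\end{lemma}

\begin{proof}
Let $I\subset K_\ell$ be the preimage of $B(\FF_\ell)$ or of the opposite Borel subgroup, so that $I\cap U(\QQ_\ell)=U^\circ$. The Iwahori factorisation gives $It^iI=U^\circ t^iI$, which is a union of $\delta^i$ cosets of $I$. The $i$-th term of the sum is therefore $c_i\theta_{i\lambda}\psi$, where $\theta_{i\lambda}$ is $\delta^{-i/2}$ times the operator $[It^iI]$.

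We use the following theorem of Bernstein (see \cite{HKP}), which holds for either choice of $I$. The map $\lambda\mapsto\theta_\lambda$ extends to a homomorphism from $X_*(T)$ to the units of the Iwahori--Hecke algebra. The $W$-invariant elements of $\mathbb C[X_*(T)]$ map to the centre, and they act on $K_\ell$-invariant vectors through the Satake isomorphism.

Now $\prod_{w\in W}(\theta_\lambda-\theta_{w\lambda})=0$. Expand this product as a polynomial in $\theta_\lambda$ with central coefficients, and apply it to $\psi$. We obtain $\prod_w(\theta_\lambda-\beta_w)\psi=0$, where the $\beta_w$ are values of characters of the dual torus at the Satake parameter. Hence $|\beta_w|=1$.
\end{proof}

We will also need the standard amplifier (cf.\ the appendix of \cite{SV}).

\begin{lemma}\label{Amplifier}
There is a finite set of non-zero dominant cocharacters with the following property. For every large $\ell$ and every tempered Satake parameter $\sigma$, the set contains a $\lambda$ for which the eigenvalue of $[K_\ell\lambda(\ell)K_\ell]$ at $\sigma$ has absolute value $\gg\ell^{\pair\rho\lambda}$.
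\end{lemma}

\begin{proof}
By Macdonald's formula the eigenvalue is $\ell^{\pair\rho\lambda}(\ch_\lambda(\sigma)+O_\lambda(\ell^{-1}))$, where $\ch_\lambda$ is the irreducible character of the dual group with highest weight $\lambda$. Fix $\lambda_0\neq0$ and write $|\ch_{\lambda_0}(\sigma)|^2=1+\sum_{\lambda\neq0}n_\lambda\ch_\lambda(\sigma)$. The finitely many non-trivial characters in this identity cannot all be small at $\sigma$.
\end{proof}

\section{Preliminaries II: Ramified principal series}\label{SecPS}

Let $\chi$ be a regular character of $T(\ZZ/q)$, where $q=p^k$, and put $V_\chi=\Ind_{I(q)}^{K_p}\chi$. For a character $\tilde\chi$ of $T(\QQ_p)$ which extends $\chi$, let $\pi(\tilde\chi)$ be the normalised principal series. Restriction to $K_p$ identifies $\pi(\tilde\chi)^{K_p(q)}$ with $V_\chi$. We write $v^\circ\in V_\chi$ for the function supported on $I(q)$ and equal to $\chi$ there.

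\subsection{Irreducibility}

Results of the following kind are well known (see \cite{Lus}), but the proof is short.

\begin{lemma}\label{Irred}
The representation $V_\chi$ of $K_p$ is irreducible.
\end{lemma}

\begin{proof}
We work in $G(\ZZ/q)$, and write $B$ for $B(\ZZ/q)$ and $G_j$ for the kernel of reduction modulo $p^j$. Suppose that $\chi(gbg^{-1})=\chi(b)$ for all $b\in B\cap g^{-1}Bg$. By Mackey's criterion it suffices to show that $g\in B$. The Bruhat decomposition modulo $p$ allows us to assume that $g=\bar u\dot w$, with $w\in W$ and $\bar u\in\Nb\cap G_1$.

The restriction of $\chi$ to $T\cap G_{k-1}$ corresponds to an element $\omega\in X^*(T)/p$ with $\pair\omega{\alpha^\vee}\neq0$ for every root $\alpha$. Since $G_1$ centralises $G_{k-1}$, our assumption gives $w\omega=\omega$. As $p\nmid|W|$, averaging lifts $\omega$ to a $w$-fixed element of $X^*(T)\otimes\ZZ_{(p)}$. This lift lies on no wall, so $w=1$.

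Suppose that $\bar u\neq1$. Then $\bar u\in G_j\setminus G_{j+1}$ for some $1\leq j\leq k-1$. Let $\sum_{\gamma>0}y_\gamma e_{-\gamma}$ be its class in $G_j/G_{j+1}=\mathfrak g(\FF_p)$, written in a Chevalley basis. Let $\beta$ have maximal height among the roots with $y_\beta\neq0$, and let $n$ be the element of the root group of $\beta$ with parameter $p^{k-1-j}a$. The commutator $c=\bar un\bar u^{-1}n^{-1}$ lies in $G_{k-1}=\mathfrak g(\FF_p)$. By the choice of $\beta$, it is congruent to $ay_\beta[e_{-\beta},e_\beta]$ modulo the span of the positive root vectors. Hence $\bar un\bar u^{-1}=cn$ lies in $B$. Since $\pair\omega{\beta^\vee}\neq0$, we have $\chi(cn)\neq1=\chi(n)$ for a suitable $a$. This is a contradiction.
\end{proof}

\begin{lemma}\label{IsPS}
Let $\pi$ be an irreducible unitary representation of $G(\QQ_p)$ with a non-zero vector $v$ on which $I(q)$ acts by $\chi$. Then $\pi\cong\pi(\tilde\chi)$ for a unitary extension $\tilde\chi$ of $\chi$, and $v$ is a multiple of $v^\circ$.
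\end{lemma}

\begin{proof}
The character $\chi$ extends to the group $J=\Nb(p^{\lceil k/2\rceil}\ZZ_p)\,T(\ZZ_p)\,N(p^{\lfloor k/2\rfloor}\ZZ_p)$. By \cite[Theorem 7.7]{Roc}, an irreducible representation contains $(J,\chi)$ if and only if it is a subquotient of some $\pi(\tilde\chi)$. The restrictions on $p$ in that paper follow from ours.

By Lemma \ref{Irred} and Frobenius reciprocity, $\pi$ contains $V_\chi$. The latter contains a $(J,\chi)$-eigenvector supported on $I(q)J$, so $\pi$ is a subquotient of some $\pi(\tilde\chi)$. Every irreducible subquotient of $\pi(\tilde\chi)$ contains $(J,\chi)$, and thus has a $K_p(q)$-fixed vector. Since $V_\chi$ is irreducible, so is $\pi(\tilde\chi)$. By unitarity, the inverse of the complex conjugate of $\tilde\chi$ equals $w\tilde\chi$ for some $w\in W$. This $w$ fixes $\chi$, so $w=1$ as in the previous proof, and $\tilde\chi$ is unitary. The last claim follows from Frobenius reciprocity and Schur's lemma.
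\end{proof}

\subsection{Approximate eigenvectors}

The next vectors play the role of the microlocal lifts of \cite{Nel2}.

\begin{proposition}\label{Lift}
Let $\chi_j$ be regular characters of $T(\ZZ/q_j)$, with $q_j\to\infty$, and let $\tilde\chi_j$ be unitary extensions. There are unit vectors $v_j\in V_{\chi_j}\subset\pi(\tilde\chi_j)$ such that, for every $t\in T(\QQ_p)$,
\[
t\cdot v_j\in V_{\chi_j}\ \text{ for all large }j,\qquad\text{and}\qquad\|t\cdot v_j-\tilde\chi_j(t)v_j\|\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Embed $C_c^\infty(\Nb(\QQ_p))$ in $\pi(\tilde\chi)$ as the space of functions supported on the open cell. This is an isometry for a suitable Haar measure on $\Nb(\QQ_p)$. On this subspace, $\tilde\chi(t)^{-1}t$ acts by the unitary operator $\tau(t)$ induced by conjugation, which does not depend on $\tilde\chi$. A function supported in $\Nb(p\ZZ_p)$ and invariant under $\Nb(q\ZZ_p)$ lies in $V_\chi$, because $K_p(q)$ is normal in $K_p$ and has an Iwahori factorisation.

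Let $u$ be the indicator function of the set of elements of $\Nb(\ZZ_p)$ whose simple root coordinates are all units. It is fixed by $\tau(T(\ZZ_p))$, and the functions $\tau(\lambda(p))u$, for $\lambda\in X_*(T)$, have disjoint supports. Let $u_m$ be their normalised sum over a box of side $m$ in $X_*(T)$. Then $\|\tau(t)u_m-u_m\|\to0$ for each $t$ as $m\to\infty$, wherever the boxes are placed. Place the $m$-th box so that the functions $\tau(\lambda(p))u_m$ with $|\lambda|\leq m$ are all supported in $\Nb(p\ZZ_p)$. These finitely many functions are $\Nb(q\ZZ_p)$-invariant once $q$ is large in terms of $m$. We may therefore take $v_j=u_{m(j)}$ for large $j$, with $m(j)\to\infty$ slowly enough.
\end{proof}

\section{Mass in the cusps}\label{SecCusp}

For a continuous function $\psi$ on $B(\QQ)\backslash G(\Ab)$ and $H\in\af$, put
\[
m_\psi(H)=e^{-2\pair\rho H}\int_K\int_{[N]}|\psi(ne^Hk)|^2\,dn\,dk .
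\]
For $\alpha\in\Delta$, let $C_\alpha\psi$ be the constant term of $\psi$ along the corresponding maximal standard parabolic subgroup. The $C_\alpha$ commute with right translation, and they induce commuting orthogonal projections on $L^2([N])$. In this section we prove the following.

\begin{theorem}\label{Decay}
There are constants $\eta,C>0$, depending only on $G$ and $s$, such that the following holds. Let $\psi$ be tempered outside a set $S$ of at most $s$ primes, and let $\alpha\in\Delta$ and $H\in\af$.
\begin{enumerate}[(a)]
\item If $C_\alpha\psi=0$, then $\displaystyle\int_0^\infty e^{\eta y}\,m_\psi(H+y\varpi_\alpha)\,dy\leq C\int_0^Cm_\psi(H+y\varpi_\alpha)\,dy$.
\item If $C_\alpha\psi=\psi$, then $\displaystyle\int_{-Y}^Ym_\psi(H+y\varpi_\alpha)\,dy\leq CY^C\int_0^Cm_\psi(H+y\varpi_\alpha)\,dy$ for all $Y\geq1$.
\end{enumerate}
\end{theorem}

\subsection{A counting lemma}

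The next lemma generalises Soundararajan's inequality for Hecke-multiplicative functions \cite{Sou}, with a smaller exponent. Let $\mathcal N$ be the set of positive integers with no prime factor in $S$.

\begin{lemma}\label{Counting}
Let $\beta\colon\mathcal N\to[0,\infty)$ satisfy
\[
\beta(d)\leq4^D\sum_{i=1}^D\beta(d\ell^i)\qquad\text{and}\qquad\beta(d\ell^D)\leq4^D\sum_{i=0}^{D-1}\beta(d\ell^i)
\]
for all $d\in\mathcal N$ and $\ell\notin S$. Put $F(x)=\sum_{d\leq x}\beta(d)$. Then $F(xe^{-y})\ll e^{-y/8D}F(x)$ for all $x>0$ and $y\geq0$, where the implied constant depends only on $D$ and $s$.
\end{lemma}

\begin{proof}
We may assume that $F(x)>0$. Put $M(y)=F(xe^{-y})$ and $\phi(y)=y/4D-\sqrt y$. The function $e^\phi M$ on $[0,\infty)$ is upper semicontinuous with compact support, so it attains its maximum at some point $y$. It suffices to bound this $y$ in terms of $D$ and $s$, for then the maximum is $\ll M(0)$.

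Suppose that $y$ is large. Put $u=y^{7/8}$ and $\theta=e^{\phi'(y)u}$, and let $\mathcal P$ be the set of primes in $[e^u,2e^u]$ outside $S$. Since $1/8D\leq\phi'(y)\leq1/4D$, we have
\[
\theta\geq2\qquad\text{and}\qquad2\theta^{2D}\leq|\mathcal P|\leq\theta^{8D}.
\]
For $d\in\mathcal N$ and $v\geq0$, let $a_v(d)$ be the number of $\ell\in\mathcal P$ with $v_\ell(d)=v$. Choose $v=v(d)$ so as to maximise $a_v(d)\theta^v$. Put $J(d)=\{1,\dots,D\}$ if $v<D$, and $J(d)=\{-1,\dots,-D\}$ if $v\geq D$. Averaging the hypothesis over the available primes gives
\begin{equation}\label{Average}
\beta(d)\leq\frac{4^D}{a_{v}(d)}\sum_{j\in J(d)}\ \sum_{\substack{\ell\in\mathcal P\\v_\ell(d)=v}}\beta(d\ell^j).
\end{equation}
We claim that every term of this sum satisfies
\begin{equation}\label{Multiplicity}
a_{v+j}(d\ell^j)=a_{v+j}(d)+1\leq2\theta^{-j}a_v(d).
\end{equation}
By maximality $a_{v+j}(d)\leq\theta^{-j}a_v(d)$, so we only need $a_v(d)\geq\theta^j$. This is clear if $j<0$. If $j>0$, then $v<D$ and $|\mathcal P|=\sum_{v'}a_{v'}(d)\leq2\theta^Da_v(d)$, so that $a_v(d)\geq\theta^D$. This proves the claim.

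We now sum \eqref{Average} over $d\leq xe^{-y}$, and collect the terms with a given $j$ and a given $d'=d\ell^j$. For each value of $v(d)$ there are at most $a_{v(d)+j}(d')$ such terms. By \eqref{Multiplicity}, their total coefficient is $\ll\theta^{-j}$. Moreover, only $O(1)$ values of $v(d)$ occur. Indeed, if $w(d)=\max_{\ell\in\mathcal P}v_\ell(d)$, then $\theta^{w(d)}\leq|\mathcal P|\theta^{v(d)}$. Thus $w(d)-8D\leq v(d)\leq w(d)$, while $|w(d)-w(d')|\leq D$. Putting $h_j=ju+D\log2$, we conclude that
\[
M(y)\ll\sum_{0<|j|\leq D}\theta^{-j}M(y-h_j).
\]
On the other hand, $u/2\leq|h_j|\leq y/2$, and $\phi''\gg y^{-3/2}$ on $[y/2,3y/2]$. The choice of $y$ and Taylor's theorem give
\[
M(y-h_j)\leq e^{\phi(y)-\phi(y-h_j)}M(y)\ll\theta^je^{-cy^{1/4}}M(y)
\]
for an absolute constant $c>0$. Hence $1\ll e^{-cy^{1/4}}$, and $y$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{Decay}}

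Fix a positive multiple $\lambda\in X_*(T)$ of $\varpi_\alpha$. The associated group $U$ is the unipotent radical which defines $C_\alpha$. It suffices to prove the theorem with $\lambda$ in place of $\varpi_\alpha$. Put $K_S=K_\infty\prod_{\ell\in S}K_\ell$, and define vectors $\Psi_y\in L^2([N]\times K_S)$ by
\[
\Psi_y(n,k)=e^{-\pair\rho{H+y\lambda}}\,\psi(ne^{H+y\lambda}k),\qquad\text{so that}\quad\|\Psi_y\|^2=m_\psi(H+y\lambda).
\]
For $\ell\notin S$, let $\gamma=\lambda(\ell)\in T(\QQ)$. Let $t$ be its component at $\ell$, and $\gamma_S\in K_S$ its component at the primes of $S$. Define a unitary operator by $(R_\ell\Phi)(n,k)=\Phi(\gamma^{-1}n\gamma,\gamma_S^{-1}k)$. For $m\geq0$, let $\Pi_{\ell,m}$ be the orthogonal projection onto the vectors fixed under right translation of $n$ by $t^{-m}U(\ZZ_\ell)t^m$. These projections decrease with $m$, they satisfy $\Pi_{\ell,m}R_\ell=R_\ell\Pi_{\ell,m+1}$, and operators attached to different primes commute. Also $\Pi_{\ell,0}\Psi_y=\Psi_y$.

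For $u\in U(\ZZ_\ell)$, the left invariance of $\psi$ under $\gamma$ gives
\[
\psi(ne^{H+y\lambda}k\cdot ut^i)=\psi\bigl(\gamma^{-i}nu\gamma^i\cdot e^{H+(y-i\log\ell)\lambda}\cdot\gamma_S^{-i}k\bigr).
\]
Lemma \ref{Seed}, with $U^\circ=U(\ZZ_\ell)$, therefore becomes
\begin{equation}\label{CuspRel}
\sum_{i=0}^Dc_i\,\Pi_{\ell,0}R_\ell^i\Psi_{y-i\log\ell}=0\qquad(y\in\RR).
\end{equation}

We first prove (b). Take the least prime $\ell\notin S$. The projection in \eqref{CuspRel} may be omitted, so the sequence $w_i=R_\ell^i\Psi_{y-i\log\ell}$, for $i\in\ZZ$, satisfies a linear recurrence whose roots lie on the unit circle. Thus $\|w_i\|\ll(1+|i|)^D\max_{-D<i'\leq0}\|w_{i'}\|$. Squaring, and integrating over $0\leq y\leq\log\ell$, gives (b).

We now prove (a). For $d\in\mathcal N$ put
\[
\pr_d=\prod_{\ell\notin S}\bigl(\Pi_{\ell,v_\ell(d)}-\Pi_{\ell,v_\ell(d)+1}\bigr).
\]
These are mutually orthogonal projections, and we claim that $\Psi_y=\sum_d\pr_d\Psi_y$. List the roots $\gamma_1,\gamma_2,\dots$ of $U$ by increasing height, and let $U_j$ be generated by the root groups of the $\gamma_i$ with $i\geq j$. Then $U_j/U_{j+1}$ is central in $N/U_{j+1}$. So the kernel of $C_\alpha$ is the Hilbert sum, over $j$ and $c\in\QQ^\times$, of the subspaces on which $U_j(\Ab)$ acts through the character of $U_j/U_{j+1}$ given by $x\mapsto e(cx)$. Here $e$ is the standard character of $\QQ\backslash\Ab$. Each of these subspaces is stable under the $\Pi_{\ell,m}$, and is killed by $\Pi_{\ell,m}$ when $m>v_\ell(c)$. On it we therefore have $\sum_d\pr_d=\prod_\ell\Pi_{\ell,0}$, and the claim follows.

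Put $R_d=\prod R_\ell^{v_\ell(d)}$ and $b_d(z)=R_d\pr_d\Psi_{z-\log d}$ for $z\in\RR$. Applying $R_d\pr_d$ to \eqref{CuspRel}, with $y=z-\log d$, gives $\sum_ic_i\,b_{d\ell^i}(z)=0$. Hence Lemma \ref{Counting} applies to $\beta(d)=\|b_d(z)\|^2$. Let $F_z$ be the corresponding summatory function. For a suitable constant $Y_0$ the lemma gives $F_z(xe^{-Y_0})\leq\frac12F_z(x)$, and therefore
\[
F_z(e^{z-Y})\ll e^{-Y/8D}\bigl(F_z(e^z)-F_z(e^{z-Y_0})\bigr)\qquad(Y\geq0).
\]
Integrating over $z\in\RR$ and using the claim, we obtain
\[
\int_Y^\infty\|\Psi_y\|^2\,dy\ll e^{-Y/8D}\int_0^{Y_0}\|\Psi_y\|^2\,dy ,
\]
which implies (a).\qed

\begin{corollary}\label{Tight}
The measures $|\varphi|^2dg$ on $[G]$, where $\varphi$ runs over the cusp forms of norm one which are tempered outside a set of at most $s$ primes, form a tight family.
\end{corollary}

\begin{proof}
Integrate Theorem \ref{Decay}(a) over the remaining coordinates of $H$. This shows that the part of $\mathfrak S$ where $\alpha(H(g))\geq Y$ has mass $\ll e^{-\eta Y}\int_{\mathfrak S}|\varphi|^2\ll e^{-\eta Y}$.
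\end{proof}

\section{The mass of an Eisenstein series}\label{SecEis}

Let $\chi$ be regular and even, and regard it as a character of $[T]/T(\RR)^\circ\cong T(\widehat\ZZ)$. It is unramified outside $p$ and trivial at infinity. For $v\in V_\chi$, let $E(v,\nu)$ be the Eisenstein series on $[G]$ formed from $v$ at $p$ and from the normalised spherical vectors at the other places. Throughout this section $v$ is a unit vector, $\nu$ lies in a fixed compact subset of $i\af^*$, and $q\to\infty$. The function $E=E(v,\nu)$ is then tempered outside $\{p\}$. We put
\[
Z_q=z_G(\log q)^r .
\]

\subsection{The Maass--Selberg relations}

For large $\tau$, let $\Lambda^\tau$ be Arthur's truncation operator with parameter $\tau\rho^\vee$. Given a compact subset of $[G]$, the operator $\Lambda^\tau$ leaves functions unchanged on it once $\tau$ is large enough.

\begin{proposition}\label{MS}
For fixed $\tau$ we have $\|\Lambda^\tau E\|^2=(1+o(1))Z_q$, uniformly in $\chi$, $\nu$ and $v$.
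\end{proposition}

\begin{proof}
We first compute the intertwining operators $M(w,\nu)$. The local operator at $p$ restricts to a $K_p$-map $V_\chi\to V_{w\chi}$, and by Lemma \ref{Irred} such a map is unique up to a scalar. Since $\Nb(\QQ_p)\cap B(\QQ_p)I(q)=\Nb(q\ZZ_p)$, the image of $v^\circ$ takes the value $q^{-\operatorname{length}(w)}$ at $\dot w$. So this map does not depend on $\nu$. By the Gindikin--Karpelevich formula, $M(w,\nu)v$ depends on $\nu$ only through the factor
\[
\prod_{\alpha>0,\ w\alpha<0}c_\alpha(\pair\nu{\alpha^\vee}),\qquad c_\alpha(z)=\frac{L^*(z,\chi\circ\alpha^\vee)}{L^*(1+z,\chi\circ\alpha^\vee)},
\]
where $L^*(z,\cdot)=\pi^{-z/2}\Gamma(z/2)L(z,\cdot)$.

We now apply Langlands' formula for the inner product of truncated Eisenstein series \cite[Proposition 15.3]{Art3}. The operators $M(w,\nu)$ are unitary. The characters $w\chi$ are distinct, so the terms indexed by two different Weyl elements vanish. What remains is
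\begin{equation}\label{MSformula}
\|\Lambda^\tau E\|^2=\lim_{\lambda\to0}\sum_{w\in W}\frac{e^{\pair{w\lambda}{\tau\rho^\vee}}}{\prod_{\beta\in\Delta}\pair{w\lambda}{\beta^\vee}}\prod_{\alpha>0,\ w\alpha<0}g_\alpha(\pair\lambda{\alpha^\vee}),\qquad g_\alpha(z)=\frac{c_\alpha(\pair\nu{\alpha^\vee}+z)}{c_\alpha(\pair\nu{\alpha^\vee})}.
\end{equation}
This sum is holomorphic at $\lambda=0$ for any holomorphic germs $g_\alpha$ with $g_\alpha(0)=1$, by \cite[Lemma 17.1]{Art3}. It is also affine in each $g_\alpha$. So adding $z^2h(z)$ to $g_\alpha$ changes it by $\pair\lambda{\alpha^\vee}$ times a holomorphic function, and the limit depends only on the numbers $l_\alpha=-g_\alpha'(0)$.

Write $\pair\nu{\alpha^\vee}=i\theta$, and let $\varrho$ run over the zeros of $L^*(z)=L^*(z,\chi\circ\alpha^\vee)$. The functional equation and the Hadamard product give $l_\alpha=l(1)$, where
\[
l(\sigma)=\log q+2\re\frac{{L^*}'}{L^*}(\sigma+i\theta)=2\sum_\varrho\re\frac1{\sigma+i\theta-\varrho}.
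\]
The character $\chi\circ\alpha^\vee$ has order divisible by $p$, so it is not real. By Iwaniec's zero-free region \cite{Iwa}, the zeros with $|\operatorname{Im}\varrho-\theta|\leq1$ satisfy $1-\re\varrho\gg(\log q\log\log q)^{-3/4}$. Put $\epsilon=(\log q)^{-9/10}$. When $\sigma$ moves from $1$ to $1+\epsilon$, the positive term attached to each of these zeros changes by a factor $1+o(1)$, uniformly. The other terms change by $O(\epsilon\log q)$ in total. The Dirichlet series gives $l(1+\epsilon)=\log q+O(\epsilon^{-1})$. Hence $l_\alpha=(1+o(1))\log q$.

Finally, take $g_\alpha(z)=e^{-l_\alpha z}$ in \eqref{MSformula}. By \cite[Lemma 17.2]{Art3}, the limit is the volume of the Minkowski sum of the convex hull of $W\tau\rho^\vee$ and the segments $[-l_\alpha,0]\alpha^\vee$, for $\alpha>0$. This volume is asymptotic to $z_G(\log q)^r$.
\end{proof}

\subsection{Removing the truncation}

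\begin{proposition}\label{EisMass}
The measures $Z_q^{-1}|E|^2dg$ are bounded on compact sets, and each of their vague limits as $q\to\infty$ is a probability measure on $[G]$.
\end{proposition}

\begin{proof}
By Proposition \ref{MS}, any fixed compact set has mass at most $1+o(1)$. We must find compact sets whose mass is close to $1$.

For $I\subset\Delta$, let $P_I$ be the standard parabolic subgroup whose Levi subgroup has simple roots $I$. The proof of \cite[Lemma 1.4]{Art2} gives
\[
\Lambda^\tau E(g)=\sum_{I\subset J\subset\Delta}\pm\sum_{\gamma\in P_I(\QQ)\backslash G(\QQ)}\mathbf 1_{I,J}(\gamma g)E_{I,J}(\gamma g),\qquad E_{I,J}=\prod_{\alpha\in J\setminus I}(1-C_\alpha)\prod_{\alpha\notin J}C_\alpha E ,
\]
and shows that the sum of the absolute values is rapidly decreasing. Here $\mathbf 1_{I,J}$ is the indicator function written $F^{P_I}\sigma_{P_I}^{P_J}$ by Arthur. It vanishes if $I=J\neq\Delta$, and $\mathbf 1_{\Delta,\Delta}$ is the indicator function of a relatively compact set $\Omega_\tau\subset[G]$.

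The operator $\Lambda^\tau$ is a self-adjoint idempotent, so $\|\Lambda^\tau E\|^2=\int\Lambda^\tau E\cdot\overline E$. Unfold this integral, and integrate first over the unipotent radical of $P_I$. There the map $E\mapsto E_{I,J}$ is an orthogonal projection, so we obtain
\begin{equation}\label{TruncError}
\Bigl|\,\|\Lambda^\tau E\|^2-\int_{\Omega_\tau}|E|^2\Bigr|\leq\sum_{I\subsetneq J}\int_{P_I(\QQ)\backslash G(\Ab)}\mathbf 1_{I,J}\,|E_{I,J}|^2 .
\end{equation}

Fix $I\subsetneq J$. By \cite[\S6]{Art1}, and in particular Corollary 6.2 there, each point in the support of $\mathbf 1_{I,J}$ has a representative $g$ for which $H=H(g)$ has the following properties. Write $H-\tau\rho^\vee=H'+H''$, where $H'$ is in the span of the coroots of $I$ and $H''$ is killed by $I$. Then:
\begin{itemize}
\item $\beta(H)\geq-c_0$ for $\beta\in I$, and $H'$ is a non-positive combination of the coroots of $I$;
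\item $\alpha(H'')>0$ for $\alpha\in J\setminus I$, and $|H''|\ll\sum_{\alpha\in J\setminus I}\alpha(H'')$.
\end{itemize}
The first property implies that $|H'|\ll\tau$, and that $\alpha(H')\geq0$ for $\alpha\notin I$. Write $H=\sum y_\alpha\varpi_\alpha$ and $u=\sum_{\alpha\in J\setminus I}y_\alpha$. Then
\[
-c_0\leq y_\beta\ll\tau\quad(\beta\in I),\qquad y_\alpha\geq\tau\quad(\alpha\in J\setminus I),\qquad|y_\gamma|\ll u\quad(\gamma\notin J).
\]
The term of \eqref{TruncError} indexed by $(I,J)$ is at most the integral of $m_{E_{I,J}}$ over this region.

The function $E_{I,J}$ is tempered outside $\{p\}$. Applying Theorem \ref{Decay}(b) to each $\gamma\notin J$ restricts $y_\gamma$ to $[0,C]$, at the cost of a factor $u^{O(1)}\ll e^{-\eta\tau/2}e^{\eta u}$. Applying Theorem \ref{Decay}(a) to each $\alpha\in J\setminus I$ then absorbs $e^{\eta u}$ and restricts $y_\alpha$ to $[0,C]$. Since $m_{E_{I,J}}\leq m_E$, the term is $\ll e^{-\eta\tau/2}$ times the integral of $|E|^2$ over a compact subset of $\mathfrak S$ depending only on $\tau$. By the first paragraph, this integral is $\ll Z_q$ once $q$ is large in terms of $\tau$. None of the implied constants depends on $\tau$. Thus
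\[
\liminf_{q\to\infty}Z_q^{-1}\int_{\Omega_\tau}|E|^2\geq1-O(e^{-\eta\tau/2}),
\]
and we let $\tau\to\infty$.
\end{proof}

\section{Rigidity of limit measures}\label{SecRig}

In this section $\psi_j$ and $\mu$ are as in Theorem \ref{ThmC}. After passing to a subsequence, we may assume that there is a finite set $S\ni p$ with the following property: for each $\ell\notin S$, the function $\psi_j$ is tempered at $\ell$ for all large $j$, and its Satake parameters converge. In particular $\mu$ is $K_\ell$-invariant for $\ell\notin S$.

\subsection{Orbits of reductive subgroups}

\begin{proposition}\label{NoScar}
Let $L\subsetneq G$ be a reductive $\QQ$-subgroup and let $g_0\in G(\QQ_p)$. Let $\mathcal Z\subset[G]$ be the image of the set $\{g\in G(\Ab):g_p\in L(\QQ_p)g_0\}$. Then $\mu(\mathcal Z)=0$.
\end{proposition}

\begin{proof}
The variety $G/L$ is affine of positive dimension. So there is a non-trivial irreducible representation $V$ of $G$ over $\QQ$ with a non-zero $L$-fixed vector $x$. Let $\omega$ be its highest weight, and let $\lambda$ be a dominant cocharacter whose parabolic subgroup is the stabiliser of the highest weight line. Then $\pair\omega\lambda>0$. Let $U$ and $\Ub$ be the unipotent radicals of this parabolic subgroup and of its opposite. Fix an integral model $V_\ZZ$ of the representation, and let $f\colon V_\ZZ\to\ZZ$ be a non-zero coordinate along the highest weight line. It is invariant under $\Ub$.

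Since $G(\ZZ)$ is Zariski dense, the $G(\ZZ)$-translates of $f$ span $V^*$. Choose $\ell\notin S$ so large that they span the dual of $V_\ZZ/\ell$. Let $\|\cdot\|$ be the $\ell$-adic norm defined by $V_\ZZ$, and let $t$ and $\delta$ be as in Lemma \ref{Seed}.

Two representatives of a point of $\mathcal Z$ in the given set differ by an element of $L(\QQ)$. So $y(g)=g_\ell^{-1}x$ is a well-defined function on $\mathcal Z$. The group $G(\QQ_\ell)$ preserves $\mathcal Z$, and $y(gh)=h^{-1}y(g)$. For $a\in\ZZ$ put
\[
\mathcal E=\mathcal E_a=\{g\in\mathcal Z:|f(y(g))|_\ell=\|y(g)\|=\ell^a\}.
\]
This set is stable under $K_\ell(\ell)$. By the choice of $\ell$, the $K_\ell$-translates of the sets $\mathcal E_a$ cover $\mathcal Z$. It therefore suffices to prove that $\mu(\mathcal E)=0$.

We first show that the elements $\bar u\in\Ub(\QQ_\ell)$ with $\mathcal E\bar u\cap\mathcal E\neq\varnothing$ form a bounded set. Grade $V=\bigoplus_{i\geq0}V_i$ so that $\lambda$ has weight $\pair\omega\lambda-i$ on $V_i$; then $V_0$ is the highest weight line. Write $\bar u^{-1}=\exp(\sum_{i\geq1}A_i)$, with $A_i$ of weight $-i$. There is a vector $y$ such that $y$ and $\bar u^{-1}y$ have norm $\ell^a$ and $|f(y)|_\ell=\ell^a$. The $V_i$-component of $\bar u^{-1}y$ is $A_iy_0$ plus a fixed polynomial in $y,A_1,\dots,A_{i-1}$, where $y_0$ is the $V_0$-component of $y$. The map $A\mapsto Ay_0$ is injective on the Lie algebra of $\Ub$, so the $A_i$ are bounded by induction.

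The group $t^m\Ub(\ZZ_\ell)t^{-m}$ has volume $\delta^m$ relative to $\Ub(\ZZ_\ell)$. By the previous paragraph, it contains $\gg\delta^m$ elements $\bar u$ for which the sets $\mathcal E\bar u$ are pairwise disjoint. The corresponding sets $\mathcal E\bar ut^m$ are disjoint $\Ub(\ZZ_\ell)$-translates of $\mathcal Et^m$, so
\[
\delta^m\mu(\mathcal Et^m)\ll\mu\bigl(\mathcal Et^m\Ub(\ZZ_\ell)\bigr)\qquad(m\geq0).
\]
On $\mathcal Et^m\Ub(\ZZ_\ell)$ we have $|f(y(g))|_\ell=\ell^{a+m\pair\omega\lambda}$, so these sets are disjoint for different $m$. As $\mu$ is finite, $\delta^m\mu(\mathcal Et^m)\to0$ as $m\to\infty$.

Now apply Lemma \ref{Seed} to the cocharacter $m\lambda$, with $U^\circ=U(\ell\ZZ_\ell)$. The Cauchy--Schwarz inequality gives
\[
|\psi_j(g)|^2\leq4^D\sum_{i=1}^D\delta^{mi}\int_{U^\circ}|\psi_j(gut^{mi})|^2\,du .
\]
This inequality of measures passes to the vague limit. Since $\mathcal E$ is $U^\circ$-stable, we obtain
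\[
\mu(\mathcal E)\leq4^D\sum_{i=1}^D\delta^{mi}\mu(\mathcal Et^{mi}),
\]
and the right-hand side tends to zero as $m\to\infty$.
\end{proof}

\subsection{The mass of tubes}

Fix a compact symmetric neighbourhood $O_\infty$ of the identity in $G(\RR)$, and put
\[
O_n=O_\infty\times T(\ZZ_p)K_p(p^n)\times K^p .
\]
The following is a $p$-adic version of the main estimate of \cite{SV}, and the proof follows theirs.

\begin{proposition}\label{Tubes}
There is a constant $\kappa>0$ such that $\mu(xO_n)\ll_\Omega p^{-\kappa n}$ for every compact set $\Omega\subset[G]$, every $x\in\Omega$ and every $n\geq1$.
\end{proposition}

\begin{proof}
Write $O=O_n$, and let $\tilde\mu$ be the lift of $\mu$ to $G(\Ab)$. By strong approximation we can represent $x$ in a compact subset of $G(\RR)\times K_p$ depending only on $\Omega$. Put $Q=p^{cn}$, where $c>0$ is small in terms of $G$. We may assume that $n$ is large.

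By Lemma \ref{Amplifier}, there is one $\lambda$ from a fixed finite set which works for $P\gg Q/\log Q$ primes $\ell\in[Q,2Q]$ outside $S$. That is, for these primes the limiting eigenvalue of $[K_\ell\lambda(\ell)K_\ell]$ has absolute value $\gg d^{1/2}$, where $d=Q^{\pair{2\rho}\lambda}\geq P$. Let $\mathcal R_\ell$ be a set of representatives for $K_\ell\lambda(\ell)K_\ell/K_\ell$, so that $|\mathcal R_\ell|\ll d$. Let $\mathcal R$ be the union of the $\mathcal R_\ell$ over these primes. Apply Minkowski's inequality to the eigenvalue equations, using continuous cut-off functions which decrease to the indicator function of $O$. In the limit we obtain
\begin{equation}\label{Minkowski}
Pd^{1/2}\,\tilde\mu(xO)^{1/2}\ll\sum_{h\in\mathcal R}\tilde\mu(xhO)^{1/2}.
\end{equation}

Let $\Sigma_{\ell,\ell'}$ be the set of $\gamma\in G(\QQ)$ such that $\gamma xh'\in xhO^4$ for some $h\in\mathcal R_\ell$ and $h'\in\mathcal R_{\ell'}$. We claim that $|\Sigma_{\ell,\ell'}|\ll1$. Embed $G$ in $\SL_b$ over $\ZZ$, with $T$ diagonal. The elements of $\Sigma_{\ell,\ell'}$ have bounded real entries and denominators dividing $(\ell\ell')^{O(1)}$. After conjugation by $x_p$, they are all diagonal modulo $p^n$. So for two of them, $\gamma\gamma'-\gamma'\gamma$ is a rational matrix of height $\ll Q^{O(1)}$ which is divisible by $p^n$. As $c$ is small, it is zero.

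Next, let $F$ be the monic polynomial whose roots are the distinct eigenvalues of $\gamma$. The characteristic polynomial divides $F^b$. So $F$ vanishes modulo $p^{\lfloor n/b\rfloor}$ at each diagonal entry of $x_p^{-1}\gamma x_p$, and $F(\gamma)$ is divisible by $p^{\lfloor n/b\rfloor}$. It also has height $\ll Q^{O(1)}$, so $F(\gamma)=0$ and $\gamma$ is semisimple.

Thus $\Sigma_{\ell,\ell'}$ is simultaneously diagonalisable over a number field of degree at most $b!$. The eigenvalues generate only $O(1)$ different fractional ideals. They and their inverses are bounded at every infinite place. So two eigenvalues which generate the same ideal differ by a unit of bounded degree with bounded conjugates, and there are $O(1)$ such units. This proves the claim.

The claim has two consequences. First, the map $xhO\to[G]$ has fibres of bounded size, so $\tilde\mu(xhO)\ll\mu(xhO)$. Second, let $A$ be the number of pairs $(h,h')\in\mathcal R^2$ with $xh'\in xhO^4$ in $[G]$. Then $A\ll P^2+Pd\ll Pd$. Indeed, if $\ell\neq\ell'$ then $\gamma$ determines both $h$ and $h'$, and if $\ell=\ell'$ then $\gamma$ and $h'$ determine $h$.

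Choose a maximal family $\{z_i\}$ among the points $xh\in[G]$ such that the sets $z_iO$ are disjoint. Assign each $h\in\mathcal R$ to an index $i$ with $xh\in z_iO^2$, and let $n_i$ be the number of elements assigned to $i$. Then $\sum n_i^2\leq A$. Each point of $[G]$ lies in at most $\vol(O^4)/\vol(O)\ll1$ of the sets $z_iO^3$. Therefore
\[
\sum_{h\in\mathcal R}\mu(xhO)^{1/2}\leq\sum_in_i\,\mu(z_iO^3)^{1/2}\ll A^{1/2}\ll(Pd)^{1/2}.
\]
Together with \eqref{Minkowski}, this gives $\mu(xO)\leq\tilde\mu(xO)\ll P^{-1}\ll p^{-cn/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmC}}

Put $\Gamma=G(\ZZ[1/p])$ and $Y=[G]/K^p=\Gamma\backslash G(\RR\times\QQ_p)$. We use the following case of the main theorem of \cite{EL}.

\begin{theorem}[Einsiedler--Lindenstrauss]\label{ELthm}
A $T(\QQ_p)$-invariant ergodic probability measure $\mu'$ on $Y$ has one of the following properties:
\begin{enumerate}[(i)]
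\item every element of $T(\QQ_p)$ has zero entropy for $\mu'$;
\item $\mu'$ is supported on an orbit $\Gamma L(\RR\times\QQ_p)g$, where $L$ is a proper reductive $\QQ$-subgroup of $G$;
\item $\mu'$ is the Haar measure.
\end{enumerate}
\end{theorem}

In \cite{EL} the measure is shown to be supported on an orbit of a reductive $\QQ$-group $L$. This group is an almost direct product of a torus, a factor along which the measure is Haar up to finite index, factors on which the action has rank one, and a factor of zero entropy. If $L=G$, then only one factor occurs. It is not of the first or third kind, since $G$ is almost simple and $r\geq2$. As $G(\RR\times\QQ_p)$ has no proper subgroup of finite index, we arrive at the statement above.

Decompose the image of $\mu$ on $Y$ into $T(\QQ_p)$-ergodic components. Suppose that the components of type (i) had positive total mass. Their average would be an invariant measure of zero entropy, bounded by a multiple of $\mu$. This contradicts Proposition \ref{Tubes} and Lemma \ref{EntropyLemma}.

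Let $\mu'$ be of type (ii). By Fubini's theorem, there are $l\in L(\RR\times\QQ_p)$ and $\gamma\in\Gamma$ such that $lgt\in\gamma L(\RR\times\QQ_p)g$ for a set of $t\in T(\ZZ_p)$ of positive measure. The quotients $t^{-1}t'$ of such elements are Zariski dense in $T$, so $g_pTg_p^{-1}\subset L$. The maximal split tori of $L$ over $\QQ_p$ are conjugate under $L(\QQ_p)$. Hence $g_p$ lies in one of finitely many cosets $L(\QQ_p)g_0$, which depend only on $L$. So the components of type (ii) are carried by the images of countably many of the sets $\mathcal Z$ of Proposition \ref{NoScar}, and they have total mass zero.

Almost every component is therefore the Haar measure, and Theorem \ref{ThmC} follows.\qed

\section{Equidistribution}\label{SecFinal}

\begin{proof}[Proof of Theorems \ref{ThmA} and \ref{ThmB}]
We treat the two theorems together, in three steps.

\medskip\noindent\textit{Step 1.} We attach a function $\psi_j(v)$ on $[G]$ to each smooth vector $v$ of a unitary principal series $\pi(\tilde\chi_j)$, linearly and $G(\QQ_p)$-equivariantly.

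For Theorem \ref{ThmA}, let $\tilde\chi_j$ be the component at $p$ of $\chi_je^{\pair{\nu_j}{H(\cdot)}}$, and put $\psi_j(v)=Z_{q_j}^{-1/2}E(v,\nu_j)$. The restriction of $E(v^\circ,\nu_j)$ to $G(\RR)$ is the series $E(g,\chi_j,\nu_j)$ of the introduction, and $\|v^\circ\|^{-2}=[G(\ZZ):\Gamma_0(q_j)]$. For Theorem \ref{ThmB}, Lemma \ref{IsPS} gives $\pi_{j,p}\cong\pi(\tilde\chi_j)$ and $\varphi_j=(v^\circ/\|v^\circ\|)\otimes\varphi_j^p$, and we put $\psi_j(v)=v\otimes\varphi_j^p$.

In both cases $\psi_j(v)$ is tempered outside a set of bounded cardinality. Since $\vol[G]=\prod\xi(d_i)$, both theorems follow once we show that
\begin{equation}\label{Goal}
\int_{[G]}f\,|\psi_j(v)|^2\longrightarrow\frac1{\vol[G]}\int_{[G]}f\qquad(f\in C_c(X))
\end{equation}
for $v=v^\circ/\|v^\circ\|$. For Theorem \ref{ThmB} we also use that vague convergence of probability measures to a probability measure implies weak convergence.

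\medskip\noindent\textit{Step 2.} We change the vector. We may assume that $f$ is real. The left-hand side of \eqref{Goal} is then a $K_p$-invariant Hermitian form in $v\in V_{\chi_j}$. By Lemma \ref{Irred} it takes the same value at every unit vector. We may therefore replace $v$ by the vector $v_j$ of Proposition \ref{Lift}.

\medskip\noindent\textit{Step 3.} Let $\mu$ be a vague limit of a subsequence of the measures $|\psi_j(v_j)|^2dg$. It is a probability measure by Proposition \ref{EisMass} or Corollary \ref{Tight}. For a compact set $\Omega\subset[G]$ we have $\int_\Omega|\psi_j(v)|^2\leq(1+o(1))\|v\|^2$, uniformly for $v\in V_{\chi_j}$. This is trivial for cusp forms, and follows from Proposition \ref{MS} for Eisenstein series. Apply it to $v=t\cdot v_j-\tilde\chi_j(t)v_j$, where $t\in T(\QQ_p)$. We find that the right translate of $\psi_j(v_j)$ by $t$ differs from $\tilde\chi_j(t)\psi_j(v_j)$ by $o(1)$ in $L^2(\Omega)$. As $|\tilde\chi_j(t)|=1$, the measure $\mu$ is $T(\QQ_p)$-invariant.

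By Theorem \ref{ThmC}, the pushforward of $\mu$ to $X$ is the invariant probability measure. Every subsequence has a vaguely convergent subsequence, so \eqref{Goal} follows.
\end{proof}

\appendix

\section{From tubes to entropy}

It is standard that a bound on the mass of tubes implies positive entropy (see \cite{BL,Lin}). Since $Y$ is not compact, we include a proof. Let $a=\lambda(p)$, where $\lambda$ is a strictly dominant cocharacter, and put $b=p^{\pair{2\rho}\lambda}$.

\begin{lemma}\label{EntropyLemma}
Let $\mu'$ be an $a$-invariant probability measure on $Y$. Suppose that there is a constant $\kappa>0$ such that $\mu'(xO_n)\ll_\Omega p^{-\kappa n}$ for $x$ in any compact set $\Omega$. Then $a$ has positive entropy for $\mu'$.
\end{lemma}

\begin{proof}
Choose $0<\epsilon<1/4$ with $b^{2\epsilon}\leq p^{\kappa/2}$, and a compact set $\Omega$ with $\mu'(\Omega)>1-\epsilon^2$. Choose a symmetric neighbourhood $O'$ of the identity in $G(\RR)$, with $O'^2\subset O_\infty$, and a group $J=K_p(p^m)$. Take them so small that $g\mapsto xg$ is injective on $O'^2\times(J\cup aJa^{-1}\cup a^{-1}Ja)$ for every $x\in\Omega$. For $i\leq0\leq j$ put $J_{i,j}=\bigcap_{i\leq l\leq j}a^lJa^{-l}$. By the Iwahori factorisation, the groups $J_{i,j+1}$ and $J_{i-1,j}$ have index $b$ in $J_{i,j}$, and $J_{-n,n}\subset T(\ZZ_p)K_p(p^n)$.

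Let $\mathcal P$ be a finite partition of $Y$, consisting of $Y\setminus\Omega$ and of sets in which any two points differ by an element of $O'\times J$. Call an atom $A$ of $\bigvee_{|l|\leq n}\mathcal Pa^{-l}$ \emph{good} if $A\subset\Omega$, and if $Aa^l\not\subset\Omega$ for at most $\epsilon(2n+1)$ values of $l$ with $|l|\leq n$. By Markov's inequality, the good atoms have total measure at least $1-\epsilon-\epsilon^2\geq\frac12$.

Let $A$ be good and fix $x\in A$. Write each point of $A$ as $xg$, with $g\in O'\times J$. Suppose that two points $xg$ and $xg'$ satisfy $g_p^{-1}g_p'\in J_{i,j}$, that $j<n$, and that $Aa^{j+1}\subset\Omega$. Their translates by $a^{j+1}$ differ by $a^{-j-1}g^{-1}g'a^{j+1}\in O'^2\times a^{-1}Ja$. They also differ by an element of $O'\times J$, since they lie in the same set of $\mathcal P$. By injectivity, $g_p^{-1}g_p'\in J_{i,j+1}$. The same argument applies with $i-1$ in place of $j+1$.

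Hence the components $g_p$ fall into at most $b^{\epsilon(2n+1)}$ cosets of $J_{-n,n}$. So $A$ is covered by this many sets $x'O_n$ with $x'\in\Omega$, and $\mu'(A)\ll p^{-\kappa n/2}$. The entropy of the refined partition is therefore at least $\frac14\kappa n\log p-O(1)$, which proves the lemma.
\end{proof}

\end{document}
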